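# Douady's conjecture for rational maps and maps of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Siegel disk and every Herman ring of a rational map of degree at least two has a Brjuno rotation number. The same holds for transcendental maps with finitely many singular values. If the rotation number is not a Herman number, the return map is univalent on a neighborhood of the closure of the domain. We also prove that Herman's condition is optimal in the Arnold family. No high type assumption is made.

## 1. Introduction

Let $\alpha\in(0,1)$ be irrational, with convergents $p_n/q_n$. It is a *Brjuno number* if $\sum q_n^{-1}\log q_{n+1}<\infty$. It is a *Herman number* if every analytic circle diffeomorphism with rotation number $\alpha$ is analytically linearizable. Herman numbers form a proper subset of the Brjuno numbers [Y2].

### Previous results

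A holomorphic germ with multiplier $e^{2\pi i\alpha}$ is linearizable when $\alpha$ is Brjuno (see [Y1]). Douady [Do] conjectured the converse for polynomials and rational maps of degree at least two.

Yoccoz [Y1] proved it for quadratic polynomials. Generic cases and special families, some of them transcendental, were treated by Pérez-Marco [PM], Geyer [Ge], Okuyama [Ok], Buff–Chéritat [BC2] and Cheraghi [C1], among others. The strongest result to date is due to Dudko, Luo and Zhang [DLZ]. Using a reduction of Buff, Chéritat and Roesch [BCR], they proved the conjecture for all polynomials. They list the rational case as a conjecture [DLZ, §1.1].

It is also conjectured, for polynomials and rational maps, that the boundary of a Siegel disk contains a critical point exactly when $\alpha$ is Herman [DLZ, §1.2]. Shishikura–Yang [SY] and Cheraghi [C2] proved this for quadratic polynomials and the Inou–Shishikura class when $\alpha$ has high type. Lim [Li] has announced an extension of their description to all quadratic polynomials.

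Geyer [Ge] proved that the Arnold family contains *some* analytically linearizable map with rotation number $\alpha$ exactly when $\alpha$ is Brjuno.

### New results

Following Epstein [Ep], a *finite type map* is a holomorphic map $f:W\to\hat{\mathbb C}$, with $W\subset\hat{\mathbb C}$ open, such that:

- $f$ is nowhere locally constant and has no removable isolated singularity;
- $f$ is a covering over $\hat{\mathbb C}\setminus S$ for some finite set $S$.

Rational maps are of finite type, as are entire and meromorphic functions with finitely many singular values. The class is closed under iteration [Ep].

A *rotation domain* of period $p$ is a domain $\Delta$ on which $f^p$ is conformally conjugate to an irrational rotation of the unit disk $\mathbb D$, or of an annulus $\{r<|z|<1\}$ with $r>0$. This includes Siegel disks and Herman rings.

**Theorem A.** *Let $f$ be a finite type map that is not a Möbius transformation. Then every rotation domain of $f$ has a Brjuno rotation number. In particular, an irrationally indifferent periodic point of a rational map of degree at least two is linearizable if and only if its rotation number is Brjuno.*

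**Theorem B.** *Let $\Delta$ be a rotation domain of period $p$ of such a map. If its rotation number is not Herman, then $f^p$ is defined and injective on a neighborhood of the closure of $\Delta$ in $\hat{\mathbb C}$. In particular, $\partial\Delta$ contains no critical point, and if $f$ is a transcendental entire or meromorphic function, then $\Delta$ is bounded.*

Herman showed that the Siegel disk at $0$ of $e^{2\pi i\alpha}(e^z-1)$ is unbounded when $\alpha$ is Herman ([He]; see [SY, §1.1]). By Theorem B, it is unbounded only then.

**Theorem C.** *Let $g_{a,b}(x)=x+a+\frac b{2\pi}\sin 2\pi x \pmod 1$, with $0<b<1$. If the irrational number $\alpha$ is not Herman, there is $b_\alpha<1$ such that no $g_{a,b}$ with rotation number $\alpha$ and $b>b_\alpha$ is analytically linearizable. Hence all Arnold diffeomorphisms with rotation number $\alpha$ are analytically linearizable if and only if $\alpha$ is Herman.*

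Theorem B gives the "only if" half of the critical point conjecture. We do not address the other half.

### Method

The guiding idea comes from Shishikura and Yang [SY, §§2.4, 5, 6]. They follow a height through a tower of domains indexed by the continued fraction, with maps between levels that contract hyperbolic metrics. Suitably scaled, the heights satisfy
$$y_n\approx\alpha_ny_{n+1}+\log\min(y_{n+1},1/\alpha_n),$$
where $(\alpha_n)$ is the Gauss orbit of $\alpha$. They compare this recursion with the Brjuno sum and with Yoccoz's description of Herman numbers.

Their tower needs the Inou–Shishikura bounds. But necessity of the arithmetic conditions uses only one inequality in the recursion, and it tolerates a constant factor and errors $O(\log q_n)$. We prove this inequality for a tower of preimages of a Jordan domain, with extremal distance as the height.

The main new tool is Proposition 5: if $f^q$ is $e^{-L}$-close to the identity along a continuum of definite size, then it is injective up to extremal distance $\gtrsim\min(1,L/q)$ from it.

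Telescoping a conformal invariant of nested domains goes back to Buff–Chéritat [BC1]. Lemma 2 adapts the proof that Julia sets are uniformly perfect [MR]. We count singular values by hyperbolic area, as Ye [Ye] does for wandering domains.

## 2. The tower and its heights

We write $\mathbb D(z,r)$ for a Euclidean disk and $\|x\|=\operatorname{dist}(x,\mathbb Z)$. Hyperbolic metrics have curvature $-1$. Put $\mathcal E(u)=\int|\nabla u|^2$ and
$$\operatorname{cap}(K,U)=\inf\{\mathcal E(u):u\in C_c^\infty(U),\ u=1\text{ near }K\}.$$
Let $W_k$ be the domain of $f^k$. The map $f^k$ is a covering over the complement of $\bigcup_{j<k}f^j(S\cap W_j)$.

### 2.1. Admissible pairs

Fix $0<\delta<1/10$. Call a continuum $X$ *small* if its spherical diameter is at most $\delta$. Its *filling* $\widehat X$ is the complement of the component of $\hat{\mathbb C}\setminus X$ that contains a hemisphere. If $X$ meets $\{|z|\le3\}$, this is the usual filling in $\mathbb C$. Consider the property:

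**(F)** If $X\subset W$ and $f(X)$ are small continua, then $\widehat X\subset W$ and $f(\widehat X)\subset\widehat{f(X)}$.

**Lemma 1.** *Property (F) holds if*

1. *for every spherical disk $O$ of radius $2\delta$, all components of $f^{-1}(O)$ are simply connected, and*
2. *some three points of $W$ have mutual spherical distances greater than $4\delta$, and so do their images.*

*Every finite type map satisfies these conditions for all small $\delta$.*

*Proof.* Choose $O\supset f(X)$, and let $V$ be the component of $f^{-1}(O)$ containing $X$. Its complement is connected, avoids $X$, and contains two of the three points. So this complement is disjoint from $\widehat X$, and $f(\widehat X)\subset O$. Since $f$ is open, $\partial f(\widehat X)\subset f(X)$. Hence $f(\widehat X)\subset\widehat{f(X)}$.

For small $\delta$, condition 2 is clear, and $O$ contains at most one point of $S$. A connected covering of a punctured disk is either universal or a punctured disk. In the second case the puncture is a removable singularity of $f$, so it belongs to $W$. This gives condition 1. ∎

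Let $D\subset\mathbb D$ be a Jordan domain with analytic boundary $\gamma\subset W$. Assume that $f$ is conformally conjugate near $\gamma$ to $z\mapsto e^{2\pi i\alpha}z$, with $\gamma$ corresponding to the unit circle. Then $\gamma$ has an invariant one-sided collar in $D$.

Let $Y_k$ be the component of $f^{-k}(D)$ containing this collar, and put $B_k=D\setminus Y_k$. Since $Y_k$ avoids $\gamma$, it lies in $D$, and $B_k$ is compact. Clearly $f(Y_{k+1})\subset Y_k$. Thus $f^k(Y_{k+1})\subset Y_1\subset D$, which gives $Y_{k+1}\subset Y_k$. Therefore
$$f^j(Y_{k+i})\subset Y_k\qquad(0\le j\le i).\tag{1}$$

We call $(f,D)$ **$(N,\delta)$-admissible** if $\#S\le N$, property (F) holds, and $\operatorname{diam}B_1\ge\delta$.

Unless stated otherwise, $(f,D)$ is such a pair. *The positive constants $c,C,\kappa$ depend only on $N$ and $\delta$*, and may change from line to line.

### 2.2. Uniform perfectness

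**Lemma 2.** *There is $C$ such that the core curve of any annulus in $Y_k$ of modulus at least $C$ bounds a disk in $Y_k$. This uses only (F).*

*Proof.* Let $\sigma$ be the core curve. For $j\le k$, the map $f^j$ sends the annulus into $\mathbb D$. By the Schwarz lemma, all the $f^j(\sigma)$ are small if the modulus is large. Applying (F) $k$ times, we find that $f^k$ is defined on $\widehat\sigma$ and maps it into $\widehat{f^k(\sigma)}\subset D$. So $\widehat\sigma\subset Y_k$. ∎

Let $Y$ be $Y_k$, or its image under a Riemann map $D\to\mathbb D$. By Lemma 2, the complement of $Y$ is uniformly perfect, with a constant depending only on $\delta$. We use three standard consequences, from [BP], [Po] and [An]. Here $\rho_Y$ is the hyperbolic density.

- **(U1)** $c\le\rho_Y(z)\operatorname{dist}(z,\partial Y)\le2$.
- **(U2)** $Y$ is regular for the Dirichlet problem. If $x\in\partial Y$, and $h\ge0$ is harmonic in $Y\cap\mathbb D(x,r)$ with boundary value $1$ on $\partial Y\cap\mathbb D(x,r)$, then $h\ge c$ on $Y\cap\overline{\mathbb D}(x,r/2)$.
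- **(U3)** Hardy's inequality holds: $\int_Yu^2\rho_Y^2\le C\,\mathcal E(u)$ for $u\in H^1_0(Y)$.

### 2.3. Two heights

Let $k\ge1$. Let $v_k$ be continuous on $\overline D$, harmonic in $Y_k$, equal to $1$ on $\gamma$, and equal to $0$ on $B_k$. The first height is the extremal distance from $\gamma$ to $B_k$:
$$m_k=1/\mathcal E(v_k).$$
The sequence $m_k$ is nonincreasing. It is bounded below by the modulus of the invariant collar, so
$$\inf_k m_k>0.\tag{2}$$
This lower bound depends on the pair.

For the second height, write the universal covering of $Y_k$ as
$$\pi_k:\{0<\operatorname{Im}\zeta<\mu_k\}\to Y_k,$$
normalized so that $\zeta\mapsto\zeta+1$ is the deck transformation corresponding to $\gamma$, and $\pi_k$ extends to a diffeomorphism $\mathbb R/\mathbb Z\to\gamma$.

The midline projects to a simple closed geodesic $\Gamma_k$ of length $\pi/\mu_k$. The annulus $P_k$ between $\gamma$ and $\Gamma_k$ lies in $Y_k$ and has modulus $\mu_k/2$. Curves in $Y_k$ homotopic to $\gamma$ surround $B_1$. Hence $\mu_k\le C$ and $\operatorname{diam}\Gamma_k\ge\delta$.

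The maps in (1) lift to maps between these strips that commute with $\zeta\mapsto\zeta+1$ and preserve $\mathbb R$. By reflection, they extend to the doubled strips.

Define two measures on $\gamma$:
$$\nu_k=|\nabla v_k|\,|dz|,\qquad \lambda_k=(\pi_k)_*(dx/\mu_k).$$
Their masses are $1/m_k$ and $1/\mu_k$. For every arc $I\subset\gamma$ and $0\le j\le i$,
$$\nu_k(f^jI)\le\nu_{k+i}(I),\qquad\lambda_k(f^jI)\le\lambda_{k+i}(I).\tag{3}$$
The first inequality holds because $v_k\circ f^j\ge v_{k+i}$ on $Y_{k+i}$, with equality on $\gamma$. The second is the Schwarz lemma in the doubled strips. In particular, $\mu_k$ is nonincreasing.

**Lemma 3.** *We have $m_k\le C$. If $Q$ is one of the denominators $q_n$, then $\mu_Q\ge c\,m_{3Q}-C/Q$.*

*Proof.* We first find an arc $I$ with $\nu_k(I)\ge c$ and $\lambda_k(I)\le C$. This gives $m_k\le C$.

Use a Riemann map to identify $D$ with $\mathbb D$, so that a point of $B_k$ of largest modulus is $1-t\in(0,1)$. Let $I=\{e^{i\theta}:|\theta|\le t\}$. The annulus $\{1-t<|z|<1\}$ lies in $Y_k$, so the Schwarz lemma gives $\lambda_k\le d\theta/t$.

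By (U2), the function $h=1-v_k$ satisfies $h(1-t/2)\ge c$. Harnack's inequality gives $h((1-t/2)e^{i\theta})\ge c$ for $|\theta|\le t$. Applied again in the disks of radius $t/2$ about these points, it gives $|\nabla h|\ge c/t$ on $I$. So $I$ has the required properties.

Now take $k=2Q$, and let $|I|$ be the measure of $I$ for the invariant probability on $\gamma$. By the Denjoy–Koksma inequality, the arcs $f^jI$ with $0\le j<Q$ cover each point between $Q|I|-2$ and $Q|I|+2$ times. So do the arcs $(f|_\gamma)^{-j}I$. Summing (3) over $j$ gives
$$cQ\le Q\nu_{2Q}(I)\le\frac{Q|I|+2}{m_{3Q}},\qquad \frac{Q|I|-2}{\mu_Q}\le Q\lambda_{2Q}(I)\le CQ.$$
Eliminating $|I|$ proves the lemma. ∎

## 3. Close returns

Let $d_k$ be the hyperbolic distance in $Y_k$.

**Proposition 4.** *There is $\varepsilon_0=\varepsilon_0(N,\delta)>0$ with the following property. Let $q\ge1$ and $Q\ge3$ be integers such that*
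$$\|q\alpha\|\le\frac3Q,\qquad\varepsilon:=\frac{q\log Q}{Q\mu_Q}\le\varepsilon_0.$$
*Put $R=\frac14\log(1/\varepsilon)$. Then there is $k\in[2q,Q]$ such that every point $z$ of*
$$K=\{z\in Y_k:d_k(z,\Gamma_k)\le R\}$$
*is the center of a disk $\mathbb D(z,r)\subset Y_k$ on which $|f^q-\mathrm{id}|\le\varepsilon^{1/3}r$.*

*Proof.* For small $\varepsilon_0$ we have $\mu_Q\ge1/Q$, and $q\log Q/Q\le C\varepsilon$ is small. The product of the ratios $\mu_{(i-1)q}/\mu_{iq}$ over $2\le i\le Q/q$ is at most $CQ$. So for some $k=iq$, the numbers $a=\mu_k$ and $b=\mu_{k-q}$ satisfy
$$0\le b-a\le Ca\,\frac{q\log Q}Q\le C\varepsilon a^2.$$
Also $\|q\alpha\|\le3\varepsilon a$.

Let $\phi_0$ and $\phi_1$ be the lifts of the inclusion $Y_k\to Y_{k-q}$ and of $f^q:Y_k\to Y_{k-q}$. The function $h_j=\phi_j-\mathrm{id}$ is holomorphic and $1$-periodic on $\{|\operatorname{Im}\zeta|<a\}$, and real on $\mathbb R$. Its mean on every horizontal line is the same real number $t_j$.

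For $0<y<a$, the function $\operatorname{Im}h_j(\cdot+iy)$ has mean zero and is less than $b-y$. Hence
$$\int_0^1|\operatorname{Im}h_j(x+iy)|\,dx\le2(b-y).$$
By subharmonicity and symmetry, the left side is nondecreasing in $|y|$. It is therefore at most $2(b-a)$ for all $|y|<a$.

Integrate the standard estimate $|h_j'(\zeta)|\le C\tau^{-3}\int_{\mathbb D(\zeta,\tau)}|\operatorname{Im}h_j|$ over one period. This gives
$$|h_j-t_j|\le C(b-a)/\tau\quad\text{on }\{|\operatorname{Im}\zeta|\le a-\tau\}.$$
Take $\tau=c\,e^{-R}a$. Choose $c$ so that, in the strip $\{0<\operatorname{Im}\zeta<a\}$, points within hyperbolic distance $R+1$ of the midline have Euclidean distance at least $2\tau$ from the boundary. The last bound becomes
$$|h_j-t_j|\le C\sqrt\varepsilon\,\tau.\tag{4}$$

On $\mathbb R$, the map $\phi_0^{-1}\phi_1$ is a lift of $f^q|_\gamma$. After adding an integer to $\phi_1$, its translation number is $\pm\|q\alpha\|$. So $\phi_1(x)=\phi_0(x\pm\|q\alpha\|)$ for some real $x$. By (4), $|t_1-t_0|\le C\sqrt\varepsilon\,\tau$.

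Let $\zeta$ be within distance $R+1$ of the midline. By (4) and Rouché's theorem, $\phi_1(\zeta)=\phi_0(\zeta')$ for some $\zeta'$ with $|\zeta'-\zeta|\le C\sqrt\varepsilon\,\tau$. For $z=\pi_k(\zeta)$ this says $f^q(z)=\pi_k(\zeta')$, so $d_k(z,f^qz)\le C\sqrt\varepsilon$. By (U1),
$$|f^q(z)-z|\le C\sqrt\varepsilon\,\operatorname{dist}(z,\partial Y_k)\quad\text{whenever }d_k(z,\Gamma_k)\le R+1.$$
For $z\in K$, take $r=\frac13\operatorname{dist}(z,\partial Y_k)$. The disk $\mathbb D(z,r)$ lies within hyperbolic distance $1$ of $z$, and the conclusion follows for small $\varepsilon_0$. ∎

## 4. The capacity estimate

**Proposition 5.** *There is $L_0=L_0(N,\delta)$ with the following property. Let $F=f^q$ with $q\ge1$, let $L\ge L_0$, and let $K\subset\mathbb D$ be a continuum with $\operatorname{diam}K\ge\delta$. Suppose every $z\in K$ is the center of a disk $\mathbb D(z,r)\subset W_q\cap\mathbb D$ on which $|F-\mathrm{id}|\le e^{-L}r$. Then $F$ is defined and injective on a bounded domain $U\supset K$ with*
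$$\operatorname{cap}(K,U)\le C(1+q/L).$$

*Proof.* Add $0,1,\infty$ to $S$, and put $Z=\bigcup_{j=0}^qf^j(S\cap W_j)$. Then $\#Z\le Cq$, and $F$ is a covering over $\hat{\mathbb C}\setminus Z$. Moreover,
$$F(z)\notin Z\ \Longrightarrow\ f^j(z)\notin\{0,1,\infty\}\quad(0\le j\le q).\tag{5}$$

**Step 1. A subharmonic function.** Let $V$ be the set of $z\in W_q\cap\mathbb C$ with $F(z)\ne\infty$ and $F'(z)\ne0$. For $z\in V$, let $d(z)$ be the largest number in $(0,\delta]$ for which $F$ has an inverse branch
$$G_z:\mathbb D(F(z),d(z))\to W_q\cap\mathbb C,\qquad G_z(F(z))=z.$$
For $z'$ in the image of $G_z$, comparison of disks gives
$$|d(z')-d(z)|\le|F(z')-F(z)|.\tag{6}$$
In particular, $d$ is continuous.

If $d(z)<\delta$, there is a point $s$ with $|s-F(z)|=d(z)$ across which $G_z$ does not extend as such a branch. Necessarily $s\in Z$. For $z'$ near $z$ we have $d(z')\le|F(z')-s|$, with equality at $z$. If instead $d(z)=\delta$, then $d(z')\le d(z)$.

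So at each point, $-\log d$ is touched from below by a harmonic function, and hence it is subharmonic. Therefore
$$u(z)=\log\frac{|F(z)-z|}{d(z)}$$
is subharmonic on $V$.

**Step 2. A set where $F$ is injective.** Define the open set
$$U_0=\bigl\{z\in V:\ |z|<2,\ \ |G_z-\mathrm{id}|<d(z)/100\text{ on }\overline{\mathbb D}(F(z),d(z)/2)\bigr\}.$$
On $U_0$ we have $u<0$.

Suppose $z,z'\in U_0$ have the same image $w$, with $d(z')\le d(z)$. Then $|z'-w|<d(z)/100$. By Rouché's theorem, $z'=G_z(\xi)$ for some $\xi$. Applying $F$ gives $\xi=w$, so $z'=z$. Thus $F$ is injective on $U_0$.

For $z\in U_0$ and $w=F(z)$, Cauchy's estimates give
$$|G_z'(w)-1|\le0.02,\qquad d(z)|G_z''(w)|\le0.08.\tag{7}$$

**Step 3. The area bound.** We show that
$$\inf_{U_0}d>0,\qquad\int_{U_0}d^{-2}\le Cq.\tag{8}$$
Let $z\in U_0$ with $d=d(z)<\delta$. Put $w=F(z)$, and take $s$ as in Step 1. We claim that for a large $\Lambda=\Lambda(\delta)>e^{2\pi}$, the annulus
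$$\mathcal A=\{\xi:d/\Lambda<|\xi-s|<\Lambda d\}$$
meets $Z$.

Suppose not. Lift $\zeta\mapsto s+(w-s)e^\zeta$ through $F$ to a map $g$ on $\{|\operatorname{Re}\zeta|<\log\Lambda\}$ with $g(0)=z$. By (5), $g$ has no poles.

If $g$ is not $2\pi i$-periodic, uniqueness of lifts shows that it is injective on $\mathbb D(0,2\pi)$. Bieberbach's inequality then gives $|g''(0)/g'(0)|\le2/\pi$. But by (7),
$$\left|\frac{g''(0)}{g'(0)}\right|=\left|1+(w-s)\frac{G_z''(w)}{G_z'(w)}\right|>0.9.$$
So $g$ is periodic, and the germ of $G_z$ at $w$ extends to a single-valued inverse branch $G$ on $\mathcal A$.

Let $\sigma=\partial\mathbb D(s,d)$ and $\sigma_j=f^j(G(\sigma))$ for $0\le j\le q$. By (5), the maps $f^j\circ G$ omit $0,1,\infty$. So all the $\sigma_j$ are small if $\Lambda$ is large, by the Schwarz lemma.

By (F), $F$ is defined on $\widehat{\sigma_0}$ and maps it into $\widehat\sigma$. Both fillings are bounded, because $|z|,|w|<3$. Since $F:\sigma_0\to\sigma$ is a homeomorphism, the argument principle shows that $F$ maps the inside of $\sigma_0$ conformally onto $\mathbb D(s,d)$. Thus $G$ extends to $\mathbb D(s,\Lambda d)$. This contradicts the maximality of $d$ and proves the claim.

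Choose $s'\in Z\cap\mathcal A$. Since $Z$ is finite and $0<|s-s'|<\Lambda d$, the first part of (8) follows. If $w\notin Z$, we also get
$$\rho_{\hat{\mathbb C}\setminus Z}(w)\ge\rho_{\mathbb C\setminus\{s,s'\}}(w)\ge c/d.$$
On $U_0$, the map $F$ is injective and $|F'|\ge1/2$. By Gauss–Bonnet,
$$\int_{U_0}d^{-2}\le\frac{4\pi}{\delta^2}+C\int\rho_{\hat{\mathbb C}\setminus Z}^2=\frac{4\pi}{\delta^2}+2\pi C(\#Z-2).$$
This proves (8).

**Step 4. Propagation of smallness.** Let $L_0$ be large. For $z\in K$, the map $F$ is univalent on $\mathbb D(z,r/2)$, and the image contains $\mathbb D(F(z),r/4)$. Hence $z\in V$ and $d(z)\ge\delta r$. It follows that
$$u\le-L/2\ \text{ on }K,\qquad\operatorname{diam}F(K)>\delta/2.$$

We claim that there is an absolute constant $A_0$ such that:

$(*)$ *If $T$ is connected, $K\subset T\subset V$, and $u\le-A_0$ on $T$, then for every $x\in T$ the set $\mathbb D(x,d(x)/10)\cap\mathbb D(0,2)$ lies in $U_0$, and $d(x)/2\le d\le2d(x)$ on it.*

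Fix $x\in T$. Put $w=F(x)$, $d=d(x)$ and $g(\zeta)=(G_x(w+d\zeta)-w)/d$. This map is univalent on $\mathbb D$, and $|g(0)|\le e^{-A_0}$.

Since $\operatorname{diam}F(T)>d/2$, the connected set $T$ meets each Jordan curve $G_x(\partial\mathbb D(w,td))$ with $0<t\le1/4$. By (6), every circle $|\zeta|=t\le1/4$ therefore contains a point where $|g(\zeta)-\zeta|\le2e^{-A_0}$.

By Koebe's theorem, univalent maps with these properties form a normal family. As $A_0\to\infty$, any limit has a fixed point on each of these circles, and so is the identity. Thus for a large absolute $A_0$,
$$|g-\mathrm{id}|\le10^{-3}\quad\text{on }\mathbb D(0,0.9).$$
By Rouché's theorem, every $z\in\mathbb D(x,d/10)$ equals $G_x(\xi)$ for some $\xi$ with $|\xi-w|\le0.11d$. By (6), $0.89d\le d(z)\le1.11d$. So $G_z=G_x$ on $\overline{\mathbb D}(\xi,d(z)/2)\subset\mathbb D(w,0.9d)$, and $(*)$ follows.

Take $L_0>2A_0$. Applying $(*)$ with $T=K$ gives $K\subset U_0$. Let $U$ be the component of $U_0$ containing $K$.

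**Step 5. The capacity.** Let $\varphi\in H_0^1(U)$ be the capacitary potential of $K$ in $U$, and write $\mathcal C=\operatorname{cap}(K,U)=\mathcal E(\varphi)$. The function $\varphi$ is the increasing limit of the potentials of $K$ in smooth domains exhausting $U$. The maximum principle in those domains gives
$$u\le-\frac L2\varphi,\qquad\varphi\le\varphi_0:=\min\left\{1,\frac{\log^+(2/|z|)}{\log2}\right\}.$$
It also shows that $\{\varphi>t\}$ is connected for $0<t<1$.

Take $t=2A_0/L$ and $T=\{\varphi>t\}$. Then $(*)$ applies to $T$. Define
$$\chi(z)=\sup_{x\in T}\left(1-\frac{10|z-x|}{d(x)}\right)^+,\qquad\psi=\min\{\chi,\varphi_0/t\}.$$
The function $\psi$ is Lipschitz by (8). It equals $1$ on $T$, and it vanishes outside $U$ by $(*)$. So $\psi\in H^1_0(U)$. Where $\psi>0$, $(*)$ gives $|\nabla\chi|\le C/d$ almost everywhere. Hence, by (8),
$$\mathcal E(\psi)\le Cq+\mathcal E(\min\{1,\varphi_0/t\})\le Cq+C/t.$$

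Every $\eta\in H^1_0(U)$ equal to $1$ near $K$ satisfies $\int\nabla\varphi\cdot\nabla\eta=\mathcal C$. Taking $\eta=\min\{1,\varphi/t\}$ gives $\int_{U\setminus T}|\nabla\varphi|^2=t\mathcal C$. Taking $\eta=\psi$ and using Cauchy–Schwarz gives $\mathcal C^2\le t\mathcal C\,\mathcal E(\psi)$. Therefore
$$\mathcal C\le t\,\mathcal E(\psi)\le C(1+q/L).\qquad∎$$

## 5. The height recursion and Theorem A

Put
$$H_n=m_{3q_n},\qquad X_n=q_{n+1}H_{n+1}.$$

**Proposition 6.** *There are $A,c>0$, depending only on $N$ and $\delta$, such that if $q_n\ge A$ and $X_n\ge(q_n\log q_{n+1})^A$, then*
$$H_n\ge H_{n+1}+c\min\left\{1,\frac{\log X_n}{q_n}\right\}.$$

*Proof.* Let $q=3q_n$ and $Q=q_{n+1}$, so that $\|q\alpha\|\le3/Q$. If $A$ is large, Lemma 3 gives $\mu_Q\ge cH_{n+1}$, and then
$$\varepsilon=\frac{q\log Q}{Q\mu_Q}\le X_n^{-1/2}\le q_n^{-A/2}.$$
Proposition 4 provides $k$, $R$ and the continuum $K\supset\Gamma_k$. Proposition 5, with $F=f^q$ and $L=\frac13\log(1/\varepsilon)$, provides $U$. Let $\Omega$ be the bounded Jordan domain with boundary $\Gamma_k$.

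We construct two functions on $\overline D$ that equal $1$ on $\gamma$ and $0$ on $B_q$, and whose gradients are orthogonal.

**The first function.** We cut off $v=v_k$, using an Agmon-type decay estimate. Let $t(z)=d_k(z,\Gamma_k)$ on $Y_k\cap\Omega$, and $t=0$ on $\overline{P_k}$. For integers $i\ge0$, put
$$\chi_i=\min\{1,(t-i)^+\},\qquad J_i=\int_{\{t>i\}}v^2\rho_{Y_k}^2.$$
The functions $\chi_iv$ and $\chi_i^2v$ lie in $H_0^1(Y_k)$, so their gradients are orthogonal to $\nabla v$. With (U3), this gives
$$cJ_{i+1}\le\mathcal E(\chi_iv)=\int v^2|\nabla\chi_i|^2\le\int_{\{i<t\le i+1\}}v^2\rho_{Y_k}^2.$$
The set $\{0<t\le1\}$ has hyperbolic area at most $C/\mu_k$. So the case $i=0$ gives $J_0\le C/\mu_k$. In general, the right side is $J_i-J_{i+1}$, and hence $J_i\le(1+c)^{-i}J_0$.

Take $i=\lfloor R\rfloor-1$ and $w_1=(1-\chi_i)v$, extended by zero on $B_k$. It equals $1$ on $\gamma$ and vanishes outside $\overline{P_k}\cup K$. Its energy satisfies
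$$\mathcal E(w_1)=\mathcal E(v)+\mathcal E(\chi_iv)\le\frac1{m_k}+\frac{C\varepsilon^\kappa}{\mu_k}\le\frac{1+C\varepsilon^\kappa}{H_{n+1}}.$$
Since $H_{n+1}\le C$, we obtain
$$1/\mathcal E(w_1)\ge H_{n+1}-C\varepsilon^\kappa.\tag{9}$$

**The second function.** We first show that $U\cap\Omega\subset Y_q$. This set is connected, because $U$ is a domain containing $\Gamma_k$.

The image $F(\Gamma_k)$ is a Jordan curve in $D$. By (1), $F(\overline{P_k})\subset Y_{k-q}\cup\gamma$, and this set avoids $B_1$. So $F|_{\Gamma_k}$ has the same winding number about a point of $B_1$ as $F|_\gamma$, namely $+1$. Hence $F$ maps points just inside $\Gamma_k$ to points inside $F(\Gamma_k)$.

By injectivity, the connected set $F(U\cap\Omega)$ avoids $F(\Gamma_k)$. It therefore lies inside that curve, and so in $D$. Thus $U\cap\Omega$ is a connected subset of $F^{-1}(D)$ that meets $Y_q$, which proves the inclusion.

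Choose $\varphi\in C_c^\infty(U)$ equal to $1$ near $K$, with $\mathcal E(\varphi)\le C(1+q/L)$. Put $w_2=\varphi$ on $\Omega$ and $w_2=1$ on $\overline{P_k}$. Then $w_2$ vanishes on $B_q$, equals $1$ near $\overline{P_k}\cup K$, and satisfies
$$1/\mathcal E(w_2)\ge c\min\{1,(\log X_n)/q_n\}.\tag{10}$$

**Conclusion.** The gradients of $w_1$ and $w_2$ have disjoint supports. Dirichlet's principle, applied to the best convex combination of the two functions, gives
$$H_n=m_q\ge\frac1{\mathcal E(w_1)}+\frac1{\mathcal E(w_2)}.$$
For large $A$, the error $C\varepsilon^\kappa\le Cq_n^{-A\kappa/2}$ in (9) is less than half the right side of (10). ∎

**Proof of Theorem A.** Passing to an iterate, assume that the rotation domain is invariant. Let $\gamma$ be one of its invariant analytic curves.

For at least one side $D$ of $\gamma$, the set $B_1$ is nonempty. Otherwise $f$ would be rational with $f^{-1}(\gamma)=\gamma$, and so would have degree one. Conjugate by a Möbius map so that $D\subset\mathbb D$. By Lemmas 1 and 2, $B_1$ has no isolated point. Hence $(f,D)$ is admissible for some $N$ and $\delta$.

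By (2), $H_n$ decreases to a positive limit. So Proposition 6 applies to every large $n$ with $q_{n+1}\ge q_n^{2A}$, and gives
$$H_n-H_{n+1}\ge\frac c2\min\left\{1,\frac{\log q_{n+1}}{q_n}\right\}.$$
The left sides are summable. Hence the terms $q_n^{-1}\log q_{n+1}$ are summable over these $n$. For the other large $n$, the terms are at most $2Aq_n^{-1}\log q_n$, which is summable because $q_{n+2}\ge2q_n$. So $\alpha$ is Brjuno. ∎

## 6. Herman's condition

Let $\alpha$ be Brjuno. Put $\alpha_0=\alpha$, $\alpha_{n+1}=\{1/\alpha_n\}$, $\beta_{-1}=1$ and $\beta_n=\alpha_0\cdots\alpha_n$. Then $1/(2q_n)\le\beta_{n-1}\le1/q_n$. Write $\ell_n=\log(1/\alpha_n)$ and
$$\mathcal B_n=\sum_{j\ge n}\frac{\beta_{j-1}}{\beta_{n-1}}\ell_j,\qquad r_n(x)=\begin{cases}e^x,&x\le\ell_n,\\ (x-\ell_n+1)/\alpha_n,&x\ge\ell_n.\end{cases}$$
The Brjuno condition gives $\mathcal B_n<\infty$ and $\beta_{n-1}\mathcal B_n\to0$.

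An *orbit* is a sequence $(x_n)_{n\ge m}$ with $x_{n+1}=r_n(x_n)$. We use Yoccoz's theorem [Y2, §2.5], as stated in [SY, §6.1]:

> A Brjuno number $\alpha$ is Herman if and only if, for every $m$, the orbit with $x_m=0$ satisfies $x_n\ge\mathcal B_n$ for some $n>m$.

Each $r_n$ is increasing, and
$$x+1\le r_n(x)\le e^x,\qquad\alpha_nr_n(x)\ge x-\ell_n,\qquad x\le\alpha_nr_n(x)+\log r_n(x).\tag{11}$$

Call an orbit *slow* if $\liminf\beta_{n-1}x_n=0$. The next lemma shows that errors of size $O(\log q_n)$ are harmless.

**Lemma 7.** *If $\alpha$ is Brjuno but not Herman, then for every $M\ge2$ there is a slow orbit with $x_n\ge\frac M2\log q_n$ for all large $n$.*

*Proof.* We first show that there is $z_M$ such that
$$r_n(M\log z)\ge M\log r_n(z)\qquad\text{for all }n\text{ and all }z\ge z_M.\tag{12}$$
Write $w=M\log z$ and $\ell=\ell_n$. Take $z_M$ so large that $z\ge w\ge2M$ and $z^M\ge Mz$ whenever $z\ge z_M$.

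If $w\le\ell$, then $r_n(w)=z^M\ge Mz\ge M\log r_n(z)$.

If $w>\ell$, then $M\log r_n(z)\le M\ell+M\log(z+1)\le M\ell+w+1$. On the other hand,
$$(e^\ell-1)(w-\ell+1)\ge\ell(1+\ell/2)(w-\ell+1)\ge\ell(w/2+1)\ge(M+1)\ell.$$
So $r_n(w)\ge w+1+M\ell$. This proves (12).

Let $t_n$ be the supremum of the values $x_n$ that start a slow orbit at time $n$. By monotonicity, every smaller value starts a slow orbit. The second property in (11) gives $t_n\le\mathcal B_n<\infty$.

Since $\alpha$ is not Herman, some orbit with $x_m=0$ stays below $\mathcal B_n$. It is slow and satisfies $x_n\ge n-m$. Hence $t_n\to\infty$.

Fix $m$ so large that $z_m:=\exp((t_m-1)/M)$ exceeds both $t_m$ and $z_M$. The orbit $(x_n)$ with $x_m=t_m-1$ is slow. The orbit $(z_n)$ is not, so $\liminf z_n/q_n>0$. By (12) and induction, $x_n\ge M\log z_n$ for all $n\ge m$. The lemma follows. ∎

**Proposition 8.** *Suppose $\alpha$ is not Herman. Given $N$ and $\delta$, there is $c_\alpha>0$ such that every $(N,\delta)$-admissible pair with rotation number $\alpha$ satisfies $\operatorname{dist}(\gamma,B_1)\ge c_\alpha$.*

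*Proof.* By Theorem A we may assume that $\alpha$ is Brjuno. Below, $n_0$ is a large index depending only on $\alpha$, $N$ and $\delta$.

For $n\ge n_0$ we have $q_n\ge A$, $\log q_{n+1}\le q_n$ and $\log X_n\le2q_n$. Hence, for a constant $c_0=c_0(N,\delta)>0$,
$$H_n\ge H_{n+1}+c_0\beta_{n-1}(\log X_n-2A\log q_n).$$
If $X_n\ge q_n^{2A}$, this follows from Proposition 6. Otherwise it follows from $H_n\ge H_{n+1}$.

Put $y_n=H_n/(c_0\beta_{n-1})$. Then $y_{n+1}\le2X_n/c_0$. After increasing $n_0$, we get
$$y_n\ge\alpha_ny_{n+1}+\log(2y_{n+1})-3A\log q_n\qquad(n\ge n_0).\tag{13}$$
Define
$$e_n=3A\sum_{j\ge n}\frac{\beta_{j-1}}{\beta_{n-1}}\log q_j.$$
Then $e_n=\alpha_ne_{n+1}+3A\log q_n$. Also $e_n\le C\log q_n$, because $q_{j+2}\ge2q_j$. By Lemma 7, after increasing $n_0$ again, there is a slow orbit with $x_n\ge2e_n$ for all $n\ge n_0$. This orbit does not depend on the pair.

We claim that $y_n\ge x_n-e_n$ for all $n\ge n_0$. By (2) and slowness, this holds for arbitrarily large $n$. If it holds at $n+1$, then $2y_{n+1}\ge x_{n+1}$. So (13) and (11) give
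$$y_n\ge\alpha_nx_{n+1}+\log x_{n+1}-e_n\ge x_n-e_n.$$
The claim follows by downward induction.

In particular, $y_n\ge e_n$, so $q_nH_n\ge c\log q_n$ for $n\ge n_0$. By Lemma 3, there is $n_1$, depending only on $\alpha$, $N$ and $\delta$, such that
$$\mu_1\ge\mu_{q_{n_1}}\ge1/q_{n_1}.$$
The annulus $P_1$ has modulus $\mu_1/2$, and both of its boundary curves have diameter at least $\delta$. By the standard length–area estimate, their distance is bounded below in terms of $\delta$ and $q_{n_1}$. Since $B_1$ lies inside $\Gamma_1$, the proposition follows. ∎

**Proof of Theorem B.** Pass to $f^p$. Let $\Theta$ be a component of $\partial\Delta$. Let $\gamma_t$, for $t_0\le t<1$, be the invariant curves of $\Delta$ tending to $\Theta$ as $t\to1$. Let $D_t$ be the side of $\gamma_t$ containing $\Theta$. Normalize so that $D_{t_0}\subset\mathbb D$, and write $Y(t)$ and $B(t)$ for the sets $Y_1$ and $B_1$ of $(f,D_t)$.

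We show that $f$ is defined and injective near $\Theta$. If $B(t_0)$ is empty, then $f$ maps $D_{t_0}$ into itself and is a homeomorphism of its boundary. It is then injective on $D_{t_0}$, as required.

Otherwise, $B(t_0)$ has positive diameter by Lemmas 1 and 2. Both $D_{t_0}\setminus D_t$ and $Y(t)$ lie in $Y(t_0)$, so $B(t)\supset B(t_0)$. Thus all the pairs $(f,D_t)$ are admissible with the same $N$ and $\delta$. Proposition 8 gives
$$\operatorname{dist}(\gamma_t,B(t))\ge c_\alpha\quad\text{for all }t.\tag{14}$$
Every $x\in\Theta$ lies in $D_t$ and satisfies $\operatorname{dist}(x,\gamma_t)\to0$. So $x\in Y(t)\subset W$ for $t$ near $1$.

Suppose $f$ is not injective on any neighborhood of $\Theta$. Then either $f(x)=f(x')$ for distinct $x,x'\in\Theta$, or $\Theta$ contains a critical point $x=x'$. Choose $z_t\in\gamma_t$ with $z_t\to x$. In both cases there are points $z_t'\ne z_t$ with $z_t'\to x'$ and $f(z_t')=f(z_t)\in\gamma_t$.

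Since $f$ is injective on $\Delta$, we have $z_t'\notin\Delta$. As $D_{t_0}\setminus D_t\subset\Delta$, it follows that $z_t'\in D_t$ for $t$ near $1$, and hence $z_t'\in B(t)$. But $\operatorname{dist}(z_t',\gamma_t)\to0$, which contradicts (14).

Finally, $f$ maps $\Delta$ and each component of $\partial\Delta$ into itself. So $f$ is injective on $\overline\Delta$ and has no critical point there. By compactness, it is injective on a neighborhood of $\overline\Delta$. ∎

**Proof of Theorem C.** In the coordinate $z=e^{2\pi ix}$, the map $g_{a,b}$ is the restriction of
$$f(z)=e^{2\pi ia}z\exp\left(\tfrac b2(z-1/z)\right),\qquad W=\mathbb C^*.$$
This is a finite type map whose singular values are $0$, $\infty$ and two critical values (see [Ge]). Let $1/2\le b<1$. The critical values then stay in a fixed compact subset of $\mathbb C^*$.

We check the conditions of Lemma 1 with a uniform $\delta$. Condition 2 holds for the points $1,2,3$. For condition 1, a small disk $O$ containing $0$ or $\infty$ contains no other singular value, so the argument of Lemma 1 applies.

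Suppose instead that $O\subset\mathbb C^*$. Since $f$ induces the identity on $\pi_1(\mathbb C^*)$, a Jordan curve in $f^{-1}(O)$ bounds a disk in $\mathbb C^*$. By the maximum principle, $f$ maps that disk into $O$. So condition 1 holds in this case too.

Assume now that $g_{a,b}$ is analytically linearizable with rotation number $\alpha$, and take $D=\mathbb D$. We have
$$\log|f(-e^{-s})|=b\sinh s-s.$$
If $s_b$ is the positive zero of this function, then $B_1\supset[-e^{-s_b},0]$. So $(f,\mathbb D)$ is admissible with constants independent of $a$ and $b$. Proposition 8 gives $1-e^{-s_b}\ge c_\alpha$. Since $s_b\to0$ as $b\to1$, this bounds $b$ away from $1$.

For each $b$, some $a$ gives rotation number $\alpha$. The last assertion of the theorem therefore follows from the definition of Herman numbers. ∎

## References

[An] A. Ancona, *On strong barriers and an inequality of Hardy for domains in $\mathbb R^n$*, J. London Math. Soc. 34 (1986).

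[BP] A. F. Beardon, Ch. Pommerenke, *The Poincaré metric of plane domains*, J. London Math. Soc. 18 (1978).

[BC1] X. Buff, A. Chéritat, *Upper bound for the size of quadratic Siegel disks*, Invent. Math. 156 (2004).

[BC2] X. Buff, A. Chéritat, *A new proof of a conjecture of Yoccoz*, Ann. Inst. Fourier 61 (2011).

[BCR] X. Buff, A. Chéritat, P. Roesch, *Biggest bounded type Siegel disks of monic polynomials include those that stick to all critical points*, arXiv:2606.24833.

[C1] D. Cheraghi, *Typical orbits of quadratic polynomials with a neutral fixed point: non-Brjuno type*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[C2] D. Cheraghi, *Topology of irrationally indifferent attractors*, arXiv:1706.02678.

[Do] A. Douady, *Disques de Siegel et anneaux de Herman*, Astérisque 152–153 (1987).

[DLZ] D. Dudko, Y. Luo, R. Zhang, *Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials*, arXiv:2610.37468.

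[Ep] A. L. Epstein, *Towers of finite type complex analytic maps*, thesis, CUNY, 1993.

[Ge] L. Geyer, *Siegel discs, Herman rings and the Arnold family*, Trans. Amer. Math. Soc. 353 (2001).

[He] M. Herman, *Are there critical points on the boundaries of singular domains?*, Comm. Math. Phys. 99 (1985).

[Li] W. R. Lim, *Lebesgue measure of the postcritical set of neutral quadratic polynomials*, arXiv:2609.35563.

[MR] R. Mañé, L. F. da Rocha, *Julia sets are uniformly perfect*, Proc. Amer. Math. Soc. 116 (1992).

[Ok] Y. Okuyama, *Linearization problem on structurally finite entire functions*, Kodai Math. J. 28 (2005).

[PM] R. Pérez-Marco, *Total convergence or general divergence in small divisors*, Comm. Math. Phys. 223 (2001).

[Po] Ch. Pommerenke, *Uniformly perfect sets and the Poincaré metric*, Arch. Math. 32 (1979).

[SY] M. Shishikura, F. Yang, *The high type quadratic Siegel disks are Jordan domains*, arXiv:1608.04106.

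[Ye] Z. Ye, *Hyperbolic area methods in meromorphic dynamics and elliptic polynomial skew products*, arXiv:2609.30067.

[Y1] J.-C. Yoccoz, *Théorème de Siegel, nombres de Bruno et polynômes quadratiques*, Astérisque 231 (1995).

[Y2] J.-C. Yoccoz, *Analytic linearization of circle diffeomorphisms*, Lecture Notes in Math. 1784, Springer, 2002.
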